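\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ps}[1]{\langle #1\rangle}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Dimension-Free Sampling of Log-Concave Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

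\begin{document}
\maketitle

\begin{abstract}
Langevin algorithms sample a smooth and well conditioned log-concave measure on $\bR^d$ within Wasserstein distance $\eps\sqrt d$ in a number of iterations that does not depend on $d$. For general log-concave measures, such as uniform measures on convex bodies, the available bounds grow polynomially with $d$. In this work, we remove this growth. We show that every isotropic log-concave measure can be sampled to this accuracy with $O(\eps^{-10}\log(1/\eps))$ evaluations of the proximity operator of its potential. No smoothness, Lipschitz or log-Sobolev assumption is made. For strongly convex potentials, the dependence on $\eps$ improves to $\eps^{-4}\log(1/\eps)$, and we prove a matching lower bound for the algorithm. The analysis combines a discrete evolution variational inequality with a new geometric estimate: the Moreau envelope of parameter $\tau$ increases the mass of an isotropic log-concave density by a factor at most $\exp(32d\sqrt\tau)$, for all $\tau\le1/256$.
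\end{abstract}

\section{Introduction}

Drawing a sample from a high dimensional log-concave distribution is a basic step in Bayesian inference and in randomized algorithms for convex bodies. Langevin algorithms perform this step by discretizing the Wasserstein gradient flow of the relative entropy~\cite{ags,wibisono,dmm}. When the potential is smooth and strongly convex, the number of iterations needed to reach a given accuracy per coordinate does not depend on the dimension~\cite{dm,dmm}. Whether this property belongs to smooth potentials or to all convex potentials has remained open.

We answer this question for targets of the form
\begin{equation}\label{eq:target}
\mu_\star\propto\exp(-V),\qquad V=F+R,
\end{equation}
where $F:\bR^d\to\bR$ is smooth and convex, possibly zero, and $R:\bR^d\to(-\infty,+\infty]$ is an arbitrary lower semi-continuous convex function, accessed through its proximity operator. For a target whose covariance is of order one, the goal is to produce a random vector whose law $\mu$ satisfies
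\begin{equation}\label{eq:goal}
W(\mu,\mu_\star)\le\eps\sqrt d,
\end{equation}
where $W$ is the $2$-Wasserstein distance.

\paragraph{Motivation for the problem~\eqref{eq:target}--\eqref{eq:goal}.}
Every log-concave density has the form~\eqref{eq:target}. The term $R$ may be a nonsmooth prior or the indicator of a convex set, in which case its proximity operator is the projection. The normalization in~\eqref{eq:goal} is the one used by Lehec~\cite{lehec}. It reflects that $W^2$ is additive over products, and it guarantees that the expectation of $\frac1d\sum_if_i(x_i)$ is correct up to $\eps$ for all $1$-Lipschitz functions $f_i$. Matching two moments is not enough: the standard Gaussian measure is at distance of order $\sqrt d$ from the uniform measure on the isotropic cube.

\textbf{Related works.}
Bubeck, Eldan and Lehec~\cite{bel} introduced the projected Langevin algorithm, proved a bound of $\tilde O(d^7)$ iterations in total variation for convex bodies, and asked for a better dependence on the dimension and the accuracy. The closest result to ours is due to Lehec~\cite{lehec}. If $V$ is $G$-Lipschitz on its domain, he obtains~\eqref{eq:goal} after
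\begin{equation}\label{eq:lehec}
\tilde O\left(C_{\rm LS}^3\,\eps^{-4}\max\left(d/r_0^2,\;G^2/d\right)\right)
\end{equation}
projected subgradient iterations. Here $C_{\rm LS}$ is the log-Sobolev constant and $r_0$ is the distance from the starting point to the boundary. This bound is linear in $d$ for the isotropic cube, and it is larger for isotropic bodies whose log-Sobolev constant grows with $d$. Lehec also obtains a dimension-free bound for unconstrained targets with bounded $C_{\rm LS}$ and a gradient of linear growth.

Proximal versions of the Langevin algorithm were studied in~\cite{pereyra,bernton,dmm,sr}. The analysis of Salim and Richt\'arik~\cite{sr} allows $R$ to take infinite values, but it requires Sobolev regularity of the density and depends on $\int\|\nabla R\|^2d\mu_\star$. Another approach replaces $R$ by its Moreau envelope~\cite{dmp,brosse}. Its dependence on the accuracy has recently been improved for Lipschitz $R$~\cite{xz1,xz2}. For constraints, the bound of~\cite{brosse} on the smoothing error needs a smoothing parameter that decreases with $d$. Finally, geometric random walks sample an isotropic convex body from a warm start with $\tilde O(d^2)$ membership queries~\cite{kvz,zhang}. They use a weaker oracle and give total variation guarantees, so these results and ours are not comparable.

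Our starting point is the analysis of the Wasserstein proximal gradient algorithm by Salim, Korba and Luise~\cite{skl}. They prove an Evolution Variational Inequality (EVI) for each half of a splitting scheme, and use the descent inequality for $F$ to merge the remainders into a square with a favorable sign. Their backward step acts on measures and is rarely computable. We apply their argument to a scheme that acts on particles, treating the Gaussian noise as in~\cite{dmm}. The favorable square can be discarded in~\cite{skl}. Here we keep it, because it turns $V$ into its Moreau envelope.

\textbf{Contributions.}
Our main result is that~\eqref{eq:goal} can be reached for \textit{every} isotropic log-concave measure with $O(\eps^{-10}\log(1/\eps))$ proximal steps, starting from the origin (Theorem~\ref{th:cvx}). To our knowledge, no bound independent of $d$ was known for this class, or even for uniform measures on isotropic convex bodies.

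If $F$ is $\lambda$-strongly convex and $L$-smooth and $\Cov(\mu_\star)\succeq\sigma^2I$, we show that the proximal Langevin algorithm reaches the accuracy $\eps\sqrt{d/\lambda}$ in
\begin{equation}\label{eq:complexity}
O\left(\left(\frac1{\lambda\sigma^2\eps^4}+\frac L{\lambda\eps^2}\right)\log\frac1\eps\right)
\end{equation}
iterations (Theorem~\ref{th:scvx}). For a smooth potential restricted to a convex set, this removes the factor $d/r_0^2$ in~\eqref{eq:lehec}. The first term of~\eqref{eq:complexity} is optimal for the algorithm, including the logarithm (Theorem~\ref{th:lower}). Both upper bounds rest on a sharp estimate for Moreau envelopes of log-concave densities (Theorem~\ref{th:smoothing}), which holds for a smoothing parameter of constant order.

Section~\ref{sec:prelim} collects the known results that we use, and Section~\ref{sec:scheme} describes the algorithm. Upper bounds are stated in Section~\ref{sec:analysis} and lower bounds in Section~\ref{sec:lower}. The appendix contains all the proofs.

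\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

We write $\cP_2$ for the probability measures on $\bR^d$ with a finite second moment, $\cE_V(\mu)=\int Vd\mu$ for the potential energy, and $\cH(\mu)=\int\mu\log\mu$ for the negative entropy, which is $+\infty$ if $\mu$ has no density. A measure is isotropic if it is centered and has covariance $I$. The Hilbert--Schmidt norm is $\|\cdot\|_\HS$. We set $\log_-a=\max(0,-\log a)$, and scalar functions act on symmetric matrices through their eigenvalues.

A \textit{potential} is a lower semi-continuous convex function $V:\bR^d\to(-\infty,+\infty]$ such that $Z(V):=\int e^{-V}$ lies in $(0,\infty)$. A potential grows at least linearly at infinity. We denote by $\mu[V]$ the probability measure with density $e^{-V}/Z(V)$, so that
\begin{equation}\label{eq:kl}
\KL(\nu\,|\,\mu[V])=\cH(\nu)+\cE_V(\nu)+\log Z(V),\qquad\nu\in\cP_2.
\end{equation}

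\subsection{Optimal transport}

The quantity $W^2(\mu,\nu)$ is the minimum of $\E\|X-Y\|^2$ over the couplings $X\sim\mu$, $Y\sim\nu$. We need two standard inequalities. The first is the EVI of the heat flow~\cite[Lemma 5]{dmm}. If $\rho,\mu\in\cP_2$, $\cH(\mu)<\infty$ and $\nu=\rho*\mathcal N(0,2\gamma I)$, then
\begin{equation}\label{eq:heat}
W^2(\nu,\mu)\le W^2(\rho,\mu)-2\gamma\left(\cH(\nu)-\cH(\mu)\right).
\end{equation}
The second is Talagrand's inequality, see~\cite{bl}. If $U$ is an $\alpha$-strongly convex potential, then
\begin{equation}\label{eq:talagrand}
W^2(\nu,\mu[U])\le\frac2\alpha\KL(\nu\,|\,\mu[U]),\qquad\nu\in\cP_2.
\end{equation}

\subsection{Review of Moreau envelopes and log-concave measures}

The Moreau envelope of a potential $V$ is
\[
V_\tau(y)=\min_x\;V(x)+\frac1{2\tau}\|x-y\|^2,
\]
and the minimizer is $p(y)=\prox_{\tau V}(y)$. We use the following facts from convex analysis~\cite{bc}. We have $x=p(y)$ if and only if $y-x\in\tau\partial V(x)$. The function $V_\tau$ is a differentiable potential with $\tau\nabla V_\tau=I-p$. If $V$ is $\alpha$-strongly convex, then $V_\tau$ is $\alpha/(1+\alpha\tau)$-strongly convex. The maps $p$ and $I-p$ are $1$-Lipschitz, and
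\begin{equation}\label{eq:firm}
\ps{p(y)-p(y'),\,(y-p(y))-(y'-p(y'))}\ge0.
\end{equation}
At almost every $y$, the Jacobian $P(y)$ of $I-p$ exists, is symmetric, and satisfies $0\preceq P(y)\preceq I$.

The central quantity of this paper is
\[
\Phi_V(\tau):=\log\frac{Z(V_\tau)}{Z(V)}.
\]
It is nonnegative and nondecreasing in $\tau$. To bound it, we rely on two known results.

\begin{theorem}\label{th:known}
Let $V$ be a potential and $X\sim\mu[V]$.
\begin{enumerate}
\item (Fradelizi~\cite[Th. 4]{fradelizi}.) $V(\E X)\le\min V+d$.
\item (Letwin~\cite[Th. 1.2]{letwin}.) If $X$ is isotropic, then $\Var\ps{MX,X}\le8\|M\|_\HS^2$ for every symmetric matrix $M$.
\end{enumerate}
\end{theorem}

The second item is the Kannan--Lov\'asz--Simonovits conjecture for quadratic forms. With another universal constant, it also follows from the proof of the full conjecture presented in~\cite{bkl}. Both references are recent preprints. The earlier theorem of Klartag~\cite{klartag23} gives this item with $O(\log d)$ in place of $8$, and our proofs then give the same results up to powers of $\log d$.

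\section{The proximal Langevin scheme}\label{sec:scheme}

Our assumptions on the smooth term involve two constants $L\ge\lambda\ge0$.
\begin{itemize}
\item \textbf{A1.} $F$ is differentiable and $\nabla F$ is $L$-Lipschitz.
\item \textbf{A2.} $F-\frac\lambda2\|\cdot\|^2$ is convex.
\end{itemize}
The remaining assumptions concern the nonsmooth term and the target $\mu_\star=\mu[V]$.
\begin{itemize}
\item \textbf{B1.} $R$ is convex and lower semi-continuous, and $V=F+R$ is a potential.
\item \textbf{B2.} $\Cov(\mu_\star)\succeq\sigma^2I$.
\end{itemize}
Assumption \textbf{B2} always holds for some $\sigma>0$, and only names a parameter. Let $\gamma>0$, let $X_0\sim\mu_0\in\cP_2$, and let $(G_n)$ be independent standard Gaussian vectors, independent of $X_0$. The scheme is
\begin{align}
Y_{n+1}&=X_n-\gamma\nabla F(X_n)+\sqrt{2\gamma}\,G_{n+1},\label{eq:forward}\\
X_{n+1}&=\prox_{\gamma R}(Y_{n+1}).\label{eq:backward}
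\end{align}
The laws of $X_n$ and $Y_n$ are denoted by $\mu_n$ and $\nu_n$.

\begin{remark}
This is the algorithm of~\cite{sr} with exact gradients. When $R$ is an indicator, it is the algorithm of~\cite{bel}. We count iterations, each of which uses one gradient and one proximity operator. The cost of evaluating these two oracles depends on the problem and on $d$.
\end{remark}

\section{Non asymptotic analysis}\label{sec:analysis}

The discrete EVI of Section~\ref{sec:evi} bounds the bias of the scheme in terms of $\Phi_V(\gamma)$. The main difficulty is to prove that $\Phi_V(\tau)/d$ is small for a value of $\tau$ that does not depend on $d$. For the cube and fixed $\tau$, a typical point of $\mu[V_\tau]$ lies at distance of order $\sqrt d$ from the body, which is much more than the inradius. A dilation of ratio close to one does not bring such a point back. We use a nonlinear transport map instead.

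\subsection{Construction of a transport map}

The first lemma says that the covariance of a log-concave measure cannot collapse quickly under tilting.

\begin{lemma}\label{lem:cov}
Let $V$ be a potential with $\Cov(\mu[V])\succeq I$, and let $q\ge0$ be a quadratic form. Let $(\theta_t)_{t\in[0,1]}$ be a $C^1$ path with $\theta_0=0$ and $\int e^{\ps{\theta_t,x}}d\mu[V]<\infty$. Set $\phi_t=\ps{\theta_t,\cdot}-tq$ and $\rho_t=\mu[V-\phi_t]$. Then
\[
\|\log_-\Cov(\rho_1)\|_\HS\le\sqrt8\int_0^1\Var_{\rho_t}(\dot\phi_t)^{1/2}dt.
\]
\end{lemma}

The use of linear tilts to compare volumes goes back to Klartag~\cite{klartag06} and Eldan and Klartag~\cite{ek}. The differential inequality behind Lemma~\ref{lem:cov} is a form of the strong self-concordance of~\cite{llv}. We use it to build a map $b$ which sends all of $\bR^d$ to points where $V$ is controlled, and which does not compress any subspace too much.

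\begin{lemma}\label{lem:map}
Let $V$ be a potential such that $\mu[V]$ is centered and $\Cov(\mu[V])\succeq I$. There is a smooth map $b:\bR^d\to\bR^d$ with symmetric Jacobian $0\prec Db\preceq I$ such that, for every $\xi\in\bR^d$ and every symmetric matrix $0\preceq P\preceq I$,
\begin{align}
V(b(\xi))+\tfrac12\|b(\xi)\|^2&\le\min V+2d+\tfrac12\|\xi\|^2,\label{eq:b-value}\\
\log\det\left(I-P+2Db(\xi)P\right)&\ge-\sqrt{2\tr P}\;\|\xi\|.\label{eq:b-det}
\end{align}
\end{lemma}

The important feature of~\eqref{eq:b-det} is that it involves $\tr P$ and not $d$. For the projection onto a polytope, $\tr P$ will be the codimension of the face that is hit.

\subsection{A smoothing theorem}

Our transport map first applies the proximity operator, and then moves a small fraction of the way towards $b(\xi)$, where $\xi$ is the rescaled proximal residual. This yields the main estimate of the paper. The optional quadratic term is needed for Theorem~\ref{th:cvx}.

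\begin{theorem}[Smoothing]\label{th:smoothing}
Let $V$ be a potential such that $\mu[V]$ has mean $m$ and $\Cov(\mu[V])\succeq\sigma^2I$. Let $0\le\alpha\le\sigma^{-2}$ and $U=V+\frac\alpha2\|\cdot-m\|^2$. Then, for $0<\tau\le\sigma^2/256$,
\[
\Phi_U(\tau)\le32\,\frac{d\sqrt\tau}\sigma.
\]
\end{theorem}

\begin{remark}
The bound is sharp up to the constant, since $\Phi_V(\tau)=d\log(1+\sqrt{\pi\tau/6})$ for the isotropic cube. If $V$ is the indicator of a convex body $K$ with intrinsic volumes $\mathsf V_j(K)$, then $Z(V_\tau)=\sum_j(2\pi\tau)^{j/2}\mathsf V_{d-j}(K)$ is a rescaled Wills functional~\cite{hadwiger}. For isotropic $K$, the choice $\sqrt\tau=j/(32d)$ gives
\[
\mathsf V_{d-j}(K)\le(35d/j)^j\,\mathsf V_d(K),\qquad1\le j\le d.
\]
Thus the cube maximizes all these ratios, up to a factor $C^j$.
\end{remark}

The quadratic term moves the target by an amount that is also controlled per coordinate.

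\begin{lemma}\label{lem:ridge}
Let $V$ be a potential such that $\mu[V]$ is centered with covariance $\Sigma$. Let $\alpha>0$ and $U=V+\frac\alpha2\|\cdot\|^2$. Then $\int\|x\|^2d\mu[U]\le\tr\Sigma$ and
\[
W^2(\mu[V],\mu[U])\le4\alpha\|\Sigma\|_\HS^2.
\]
\end{lemma}

\subsection{Discrete EVI}\label{sec:evi}

The law $\mu_{n+1}$ may charge the boundary of the domain, so its entropy may be infinite. We therefore evaluate the energy at an auxiliary point. Assume $L\gamma\le1/10$, set $\tau=(1-5L\gamma)\gamma$, and define
\[
v_{n+1}=\nabla F(X_{n+1})+\frac{Y_{n+1}-X_{n+1}}\gamma\in\partial V(X_{n+1}),\qquad\tilde Y_{n+1}=X_{n+1}+\tau v_{n+1}.
\]
By the characterization of the proximity operator,
\begin{equation}\label{eq:aux}
X_{n+1}=\prox_{\tau V}(\tilde Y_{n+1}),\quad v_{n+1}=\nabla V_\tau(\tilde Y_{n+1}),\quad V_\tau(\tilde Y_{n+1})=V(X_{n+1})+\frac\tau2\|v_{n+1}\|^2.
\end{equation}
Let $\tilde\nu_{n+1}$ be the law of $\tilde Y_{n+1}$.

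\begin{lemma}\label{lem:entropy}
Assume \textbf{A1}, \textbf{A2}, \textbf{B1} and $L\gamma\le1/10$. Then $\cH(\tilde\nu_{n+1})\le\cH(\nu_{n+1})+11L\gamma d$.
\end{lemma}

\begin{proposition}[discrete EVI]\label{prop:evi}
Assume \textbf{A1}, \textbf{A2}, \textbf{B1} and $L\gamma\le1/10$. Then, for $n\ge0$,
\[
W^2(\mu_{n+1},\mu_\star)\le(1-\gamma\lambda)W^2(\mu_n,\mu_\star)-2\gamma\KL(\tilde\nu_{n+1}\,|\,\mu[V_\tau])+2\gamma\left(\Phi_V(\gamma)+15L\gamma d\right).
\]
\end{proposition}

No norm of a subgradient of $R$ appears in the error term. When $\lambda>0$, dropping the relative entropy and iterating gives
\begin{equation}\label{eq:iterated}
W^2(\mu_n,\mu_\star)\le(1-\gamma\lambda)^nW^2(\mu_0,\mu_\star)+\frac2\lambda\left(\Phi_V(\gamma)+15L\gamma d\right).
\end{equation}

\subsection{Convergence rates}

From now on, $\eps\in(0,1/2]$. Inserting Theorem~\ref{th:smoothing} with $\alpha=0$ into~\eqref{eq:iterated} proves our first rate.

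\begin{theorem}[Strongly convex case]\label{th:scvx}
Assume \textbf{A1}--\textbf{B2} with $\lambda>0$, and let $\gamma\le\min(\frac1{10L},\frac{\sigma^2}{256})$. Then, for $n\ge0$,
\[
W^2(\mu_n,\mu_\star)\le(1-\gamma\lambda)^nW^2(\mu_0,\mu_\star)+\frac d\lambda\left(\frac{64\sqrt\gamma}\sigma+30L\gamma\right).
\]
In particular, if $W^2(\mu_0,\mu_\star)\le d/\lambda$ and $\gamma=\min(\frac{\sigma^2\eps^4}{2^{16}},\frac{\eps^2}{120L})$, then $W^2(\mu_n,\mu_\star)\le\eps^2d/\lambda$ for all $n\ge\frac1{\gamma\lambda}\log\frac2{\eps^2}$.
\end{theorem}

This is the complexity~\eqref{eq:complexity}. The condition on $\mu_0$ holds for the Dirac mass at the minimizer of $V$, as one sees by applying~\cite[Prop. 1]{dm} to $V_\tau$ and letting $\tau\to0$. Without strong convexity, we add a small quadratic term to $F$.

\begin{theorem}[Convex case]\label{th:cvx}
Assume \textbf{A1}--\textbf{B2} with $\lambda=0$. Suppose that $\mu_\star$ is centered and $\Cov(\mu_\star)\preceq I$. Set
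\[
\alpha=\frac{\eps^2}{16},\qquad\gamma=\min\left(\frac{\sigma^2\alpha^4}{2^{12}},\frac{\alpha^2}{30(L+\alpha)}\right),
\]
and run the scheme from $X_0=0$ with $F+\frac\alpha2\|\cdot\|^2$ in place of $F$. Then $W(\mu_n,\mu_\star)\le\eps\sqrt d$ for all
\[
n\ge\frac1{\alpha\gamma}\log\frac8{\eps^2}=O\left(\left(\frac1{\sigma^2\eps^{10}}+\frac L{\eps^6}\right)\log\frac1\eps\right).
\]
\end{theorem}

Taking $F=0$, we see that the iteration
\[
X_{n+1}=\prox_{\gamma V}\left((1-\alpha\gamma)X_n+\sqrt{2\gamma}\,G_{n+1}\right)
\]
samples every isotropic log-concave measure, in every dimension, with the same $\alpha$, the same $\gamma$ and the same number of steps. The mean need not be known exactly. If the starting point and the center of the quadratic term are both shifted by $z$, then each iterate moves by at most $\|z\|$. Indeed, the distances $e_n$ between the two trajectories satisfy $e_{n+1}\le(1-\alpha\gamma)e_n+\alpha\gamma\|z\|$.

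The smoothing theorem can also be combined with any sampler designed for smooth targets.

\begin{corollary}[Reduction to the well conditioned case]\label{cor:reduction}
Let $\mu[V]$ be isotropic. There is a smooth and strongly convex potential $\tilde V$, with condition number $O(\eps^{-10})$, such that $W(\mu[V],\mu[\tilde V])\le\eps\sqrt d$. One evaluation of $\nabla\tilde V$ requires one evaluation of a proximity operator of $V$.
\end{corollary}

\section{Lower bounds}\label{sec:lower}

We first show that the term $\sqrt\gamma/\sigma$ in Theorem~\ref{th:scvx} is not an artifact of the proof. The example is a Gaussian measure restricted to a product of slightly rounded boxes. The rounding shifts the mean of the target, but it is too fine to be detected by the scheme unless $\gamma$ is small.

\begin{theorem}\label{th:lower}
There are universal constants $c,\eps_0>0$ with the following property. For all $\lambda\in(0,1]$, $\eps\le\eps_0$ and $d\ge\eps^{-2}$, there is a closed convex set $K\subset\bR^d$ containing $0$ such that $F=\frac\lambda2\|\cdot\|^2$ and the indicator $R$ of $K$ satisfy \textbf{A1}--\textbf{B2} with $L=\lambda$ and $\sigma=1/7$. Moreover, for $X_0=0$ and every step size $\gamma>0$,
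\[
W^2(\mu_n,\mu_\star)\le\frac{\eps^2d}\lambda\quad\Longrightarrow\quad n\ge\frac c{\lambda\eps^4}\log\frac1\eps.
\]
\end{theorem}

Our second example explains the quadratic term in Theorem~\ref{th:cvx}. Without it, the scheme can be slow however small the step size is, even when it starts at the mean.

\begin{proposition}\label{prop:slow}
There is a universal $c>0$ such that, for all large $d$, some centered log-concave measure $\mu_\star=\mu[V]$ with $\frac12I\preceq\Cov(\mu_\star)\preceq2I$ has the following property. The scheme with $F=0$, $R=V$, $X_0=0$ and any $\gamma\le c$ satisfies $W(\mu_n,\mu_\star)\ge c\sqrt d$ for all $n\le c\sqrt d/\gamma$.
\end{proposition}

\section{Conclusion}

Dimension-free sampling in the normalized Wasserstein distance does not require a regular potential. Given the proximity operator, a lower bound on the covariance can replace an upper bound on the Hessian. In the strongly convex case, we also determined the exact price of nonsmoothness for the proximal Langevin algorithm with a constant step size.

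Our lower bounds concern this algorithm only, and we do not claim that the exponent $10$ in Theorem~\ref{th:cvx} is optimal. The best dependence on $\eps$ among all methods that use proximity operators remains to be found.

\begin{thebibliography}{99}

\bibitem{ags} L. Ambrosio, N. Gigli, and G. Savar\'e. \textit{Gradient flows in metric spaces and in the space of probability measures}. Birkh\"auser, 2008.

\bibitem{bc} H. H. Bauschke and P. L. Combettes. \textit{Convex analysis and monotone operator theory in Hilbert spaces}. Springer, 2011.

\bibitem{bernton} E. Bernton. Langevin Monte Carlo and JKO splitting. In \textit{Conference on Learning Theory}, 2018.

\bibitem{bkl} P. Bizeul, B. Klartag, and J. Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, 2026.

\bibitem{bl} S. G. Bobkov and M. Ledoux. From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \textit{Geometric and Functional Analysis}, 10, 2000.

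\bibitem{brosse} N. Brosse, A. Durmus, \'E. Moulines, and M. Pereyra. Sampling from a log-concave distribution with compact support with proximal Langevin Monte Carlo. In \textit{Conference on Learning Theory}, 2017.

\bibitem{bel} S. Bubeck, R. Eldan, and J. Lehec. Sampling from a log-concave distribution with projected Langevin Monte Carlo. \textit{Discrete \& Computational Geometry}, 59, 2018.

\bibitem{dmm} A. Durmus, S. Majewski, and B. Miasojedow. Analysis of Langevin Monte Carlo via convex optimization. \textit{Journal of Machine Learning Research}, 20(73), 2019.

\bibitem{dm} A. Durmus and \'E. Moulines. High-dimensional Bayesian inference via the unadjusted Langevin algorithm. \textit{Bernoulli}, 25, 2019.

\bibitem{dmp} A. Durmus, \'E. Moulines, and M. Pereyra. Efficient Bayesian computation by proximal Markov chain Monte Carlo: when Langevin meets Moreau. \textit{SIAM Journal on Imaging Sciences}, 11, 2018.

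\bibitem{ek} R. Eldan and B. Klartag. Approximately Gaussian marginals and the hyperplane conjecture. \textit{Contemporary Mathematics}, 545, 2011.

\bibitem{fradelizi} M. Fradelizi. Sections of convex bodies through their centroid. \textit{Archiv der Mathematik}, 69, 1997.

\bibitem{hadwiger} H. Hadwiger. Das Wills'sche Funktional. \textit{Monatshefte f\"ur Mathematik}, 79, 1975.

\bibitem{klartag06} B. Klartag. On convex perturbations with a bounded isotropic constant. \textit{Geometric and Functional Analysis}, 16, 2006.

\bibitem{klartag23} B. Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \textit{Ars Inveniendi Analytica}, 2023.

\bibitem{kvz} Y. Kook, S. Vempala, and M. Zhang. In-and-Out: algorithmic diffusion for sampling convex bodies. In \textit{Advances in Neural Information Processing Systems}, 2024.

\bibitem{llv} A. Laddha, Y. T. Lee, and S. Vempala. Strong self-concordance and sampling. In \textit{Symposium on Theory of Computing}, 2020.

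\bibitem{lehec} J. Lehec. The Langevin Monte Carlo algorithm in the non-smooth log-concave case. \textit{Annals of Applied Probability}, 33, 2023. arXiv:2101.10695.

\bibitem{letwin} B. Letwin. The KLS constant is $O(\log^{1/4}n)$. arXiv:2607.24164, 2026.

\bibitem{pereyra} M. Pereyra. Proximal Markov chain Monte Carlo algorithms. \textit{Statistics and Computing}, 26, 2016.

\bibitem{skl} A. Salim, A. Korba, and G. Luise. The Wasserstein proximal gradient algorithm. In \textit{Advances in Neural Information Processing Systems}, 2020.

\bibitem{sr} A. Salim and P. Richt\'arik. Primal dual interpretation of the proximal stochastic gradient Langevin algorithm. In \textit{Advances in Neural Information Processing Systems}, 2020.

\bibitem{wibisono} A. Wibisono. Sampling as optimization in the space of measures: the Langevin dynamics as a composite optimization problem. In \textit{Conference on Learning Theory}, 2018.

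\bibitem{xz1} Y. Xin and Z. Zhang. Active-trace complexity bounds for Moreau--Yosida unadjusted Langevin sampling. arXiv:2608.13467, 2026.

\bibitem{xz2} Y. Xin and Z. Zhang. Near-linear accuracy bounds for Moreau--Yosida unadjusted Langevin sampling. arXiv:2609.40193, 2026.

\bibitem{zhang} R. Zhang. Hit-and-run mixes as fast as the ball walk. arXiv:2608.13487, 2026.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:cov}}

Let $\Theta$ be the set of $\theta$ such that $\int e^{\ps{\theta,x}}d\mu[V]<\infty$. It is open, because the potential $V-\ps{\theta,\cdot}$ grows at least linearly for each $\theta\in\Theta$. Since $q\ge0$, we may differentiate under the integral sign, and $\frac d{dt}\int h\,d\rho_t=\Cov_{\rho_t}(h,\dot\phi_t)$ for every polynomial $h$.

Let $m_t$ and $A_t\succ0$ be the mean and the covariance of $\rho_t$. The terms containing $\dot m_t$ vanish when we differentiate $A_t$, so
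\[
\dot A_t=\Cov_{\rho_t}\left((x-m_t)(x-m_t)^T,\dot\phi_t\right).
\]
Under $\rho_t$, the vector $\hat x=A_t^{-1/2}(x-m_t)$ is isotropic and log-concave. For symmetric $M$, the Cauchy--Schwarz inequality and Theorem~\ref{th:known} give
\begin{equation}\label{eq:selfconc}
\tr\left(MA_t^{-1/2}\dot A_tA_t^{-1/2}\right)=\Cov_{\rho_t}\left(\ps{M\hat x,\hat x},\dot\phi_t\right)\le\sqrt8\,\|M\|_\HS\Var_{\rho_t}(\dot\phi_t)^{1/2}.
\end{equation}
The function $f=(\log_-)^2$ is $C^1$ on $(0,\infty)$, with $af'(a)=-2\log_-a$. Let $g(t)=\tr f(A_t)=\|\log_-A_t\|_\HS^2$. Then $g'(t)=\tr(f'(A_t)\dot A_t)$ is the left-hand side of~\eqref{eq:selfconc} for $M=-2\log_-A_t$. Hence
\[
g'(t)\le2\sqrt{8g(t)}\,\Var_{\rho_t}(\dot\phi_t)^{1/2}.
\]
Since $A_0\succeq I$, we have $g(0)=0$. We conclude by integrating the derivative of $\sqrt{g+\eta}$ and letting $\eta\downarrow0$.

\section{Proof of Lemma~\ref{lem:map}}

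Let $\Lambda(\theta)=\log\int e^{\ps{\theta,x}}d\mu[V]$. This function is convex, lower semi-continuous by Fatou's lemma, and smooth on its open domain $\Theta$. Its gradient and its Hessian $A(\theta)\succ0$ are the mean and the covariance of $\mu[V-\ps{\theta,\cdot}]$.

For $\xi\in\bR^d$, the point $\theta(\xi)=\prox_\Lambda(\xi)\in\Theta$ is the unique solution of $\theta+\nabla\Lambda(\theta)=\xi$. We have $\theta(0)=0$ because $\mu[V]$ is centered. By the inverse function theorem, $\theta(\cdot)$ is smooth with Jacobian $(I+A)^{-1}$, where $A=A(\theta(\xi))$. Define
\[
b(\xi)=\nabla\Lambda(\theta(\xi))=\xi-\theta(\xi),\qquad\text{so that}\qquad Db(\xi)=A(I+A)^{-1}.
\]

We start with~\eqref{eq:b-value}, writing $b=b(\xi)$ and $\theta=\theta(\xi)$. The first item of Theorem~\ref{th:known}, applied to $V-\ps{\theta,\cdot}$ and then to $V$, gives
\[
V(b)-\ps{\theta,b}\le V(0)+d\le\min V+2d.
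\]
It remains to note that $\ps{\theta,b}+\frac12\|b\|^2\le\frac12\|\theta+b\|^2=\frac12\|\xi\|^2$.

For~\eqref{eq:b-det}, apply Lemma~\ref{lem:cov} with $q=0$ and $\theta_t=\theta(t\xi)$. With $A_t=A(\theta_t)$,
\[
\Var_{\rho_t}(\dot\phi_t)=\ps{A_t(I+A_t)^{-2}\xi,\xi}\le\tfrac14\|\xi\|^2,
\]
and therefore $\|\log_-A\|_\HS\le\sqrt2\,\|\xi\|$. Let $B=2Db(\xi)$. Since $2a/(1+a)\ge\min(1,a)$ for $a>0$, we have $\log B\succeq-\log_-A$. Next,
\[
\det(I+(B-I)P)=\det N,\qquad N:=I-P+P^{1/2}BP^{1/2}.
\]
Let $(e_i)$ be an orthonormal eigenbasis of $N$, and let $u_i=P^{1/2}e_i$. The $i$-th eigenvalue of $N$ is $(1-\|u_i\|^2)+\ps{u_i,Bu_i}$, which is a convex combination of $1$ and of the eigenvalues of $B$. By concavity, its logarithm is at least $\ps{u_i,(\log B)u_i}$. Summing over $i$,
\[
\log\det N\ge\tr(P\log B)\ge-\tr(P\log_-A)\ge-\|P\|_\HS\,\sqrt2\,\|\xi\|.
\]
Finally, $\|P\|_\HS^2\le\tr P$.

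\section{Proof of Theorem~\ref{th:smoothing}}

Replacing $(V,\alpha,\tau)$ by $(V(m+\sigma\,\cdot),\alpha\sigma^2,\tau/\sigma^2)$ leaves $\Phi_U(\tau)$ unchanged. We may thus assume that $m=0$, $\sigma=1$ and $\alpha\le1$.

Let $p=\prox_{\tau U}$, let $P$ be the Jacobian of $I-p$, and let $\rho=\mu[U_\tau]$. The vector field $e^{-U_\tau}\nabla U_\tau$ is locally Lipschitz, and it decays exponentially together with its derivative. Its divergence therefore has integral zero, which reads
\begin{equation}\label{eq:k}
k:=\int\tr P\,d\rho=\frac1\tau\int\|y-p(y)\|^2d\rho(y).
\end{equation}
Set $\delta=8\sqrt\tau\le1/2$. With the map $b$ given by Lemma~\ref{lem:map} for $V$, define
\[
\xi(y)=\frac{2(1-\delta)}\delta\,(y-p(y)),\qquad T(y)=(1-\delta)p(y)+\delta\,b(\xi(y)).
\]
By~\eqref{eq:k}, $\int\|\xi\|^2d\rho\le4\tau k/\delta^2=k/16$.

The map $T$ is Lipschitz, and we claim that it is injective. Suppose that $T(y)=T(y')$, and write $\xi=\xi(y)$ and $\xi'=\xi(y')$. Then
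\[
(1-\delta)\ps{p(y)-p(y'),\xi-\xi'}+\delta\ps{b(\xi)-b(\xi'),\xi-\xi'}=0.
\]
The first term is nonnegative by~\eqref{eq:firm}. The second is positive unless $\xi=\xi'$, because $Db\succ0$. Hence $\xi=\xi'$. The equality $T(y)=T(y')$ then gives $p(y)=p(y')$, and so $y=y'$.

Almost everywhere, $DT=(1-\delta)\left(I-P+2Db(\xi)P\right)$. By~\eqref{eq:b-det} and the inequality $\log(1-\delta)\ge-2\delta$,
\begin{equation}\label{eq:T-det}
\log\det DT\ge-2\delta d-\sqrt{2\tr P}\,\|\xi\|.
\end{equation}
By the convexity of $U$, the bound~\eqref{eq:b-value} and the inequality $\min V\le U(p(y))$,
\begin{equation}\label{eq:T-value}
U(T(y))\le U(p(y))+2\delta d+\frac\delta2\|\xi(y)\|^2=U_\tau(y)-\frac{\|y-p(y)\|^2}{2\tau}+2\delta d+\frac\delta2\|\xi(y)\|^2.
\end{equation}
The area formula for injective Lipschitz maps gives $Z(U)\ge\int e^{-U\circ T}\det DT$. Together with~\eqref{eq:T-det} and~\eqref{eq:T-value}, this yields
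\[
\frac{Z(U)}{Z(U_\tau)}\ge\int\exp\left(\frac{\|y-p(y)\|^2}{2\tau}-\frac\delta2\|\xi\|^2-\sqrt{2\tr P}\,\|\xi\|-4\delta d\right)d\rho(y).
\]
We now apply Jensen's inequality, the Cauchy--Schwarz inequality and~\eqref{eq:k}:
\[
-\Phi_U(\tau)\ge\frac k2-\frac k{64}-\sqrt{2k}\sqrt{\frac k{16}}-4\delta d\ge-4\delta d.
\]
The last step uses $\frac1{64}+\frac{\sqrt2}4<\frac12$. Since $4\delta=32\sqrt\tau$, the theorem follows.

\section{Proof of Lemma~\ref{lem:ridge}}

Let $q=\frac\alpha2\|\cdot\|^2$, $\rho_t=\mu[V+tq]$ and $\Delta=\int\|x\|^2d(\rho_0-\rho_1)$. Since $\frac d{dt}\int q\,d\rho_t=-\Var_{\rho_t}(q)$,
\[
\int_0^1\Var_{\rho_t}(q)\,dt=\frac{\alpha\Delta}2.
\]
In particular $\Delta\ge0$, which is the first claim. By~\eqref{eq:talagrand},
\[
W^2(\rho_0,\rho_1)\le\frac2\alpha\left(\KL(\rho_0|\rho_1)+\KL(\rho_1|\rho_0)\right)=\frac2\alpha\int q\,d(\rho_0-\rho_1)=\Delta.
\]
Let $N=\Sigma^{-1/2}\Cov(\rho_1)\Sigma^{-1/2}$. We apply Lemma~\ref{lem:cov} in the coordinates $\Sigma^{-1/2}x$, with $\theta_t=0$. With the Cauchy--Schwarz inequality, it gives $\|\log_-N\|_\HS\le2\sqrt{\alpha\Delta}$. As $\rho_0$ is centered and $I-N\preceq\log_-N$,
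\[
\Delta\le\tr\Sigma-\tr\Cov(\rho_1)=\tr\left(\Sigma(I-N)\right)\le\tr(\Sigma\log_-N)\le2\|\Sigma\|_\HS\sqrt{\alpha\Delta}.
\]
Hence $\Delta\le4\alpha\|\Sigma\|_\HS^2$.

\section{Proof of Lemma~\ref{lem:entropy}}

Write $\ell=L\gamma$. By~\eqref{eq:aux} and the definition of $v_{n+1}$, we have $Y_{n+1}=\Psi(\tilde Y_{n+1})$, where
\[
\Psi=I+(\gamma-\tau)\nabla V_\tau-\gamma\nabla F\circ\prox_{\tau V}.
\]
The Lipschitz constant of $\Psi$ is at most $\gamma/\tau+\ell\le1+11\ell$. Let $f$ be the density of $\nu_{n+1}$. It is continuous and bounded, and $\cH(\nu_{n+1})$ is finite. For every Borel set $B$, the area formula gives
\[
\tilde\nu_{n+1}(B)\le\int_{\Psi(B)}f\le\int_B(f\circ\Psi)\,|\det D\Psi|\le e^{11\ell d}\int_Bf\circ\Psi.
\]
Thus $\tilde\nu_{n+1}$ has a density $\tilde f\le e^{11\ell d}f\circ\Psi$, and
\[
\cH(\tilde\nu_{n+1})=\E\log\tilde f(\tilde Y_{n+1})\le11\ell d+\E\log f(Y_{n+1})=11\ell d+\cH(\nu_{n+1}).
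\]

\section{Proof of Proposition~\ref{prop:evi}}

Write $\ell=L\gamma$ and
\[
a=\nabla F(X_n),\qquad g=\frac{Y_{n+1}-X_{n+1}}\gamma\in\partial R(X_{n+1}),\qquad w=a+g.
\]
These vectors are square integrable, because the maps in the scheme are Lipschitz. The variable $R(X_{n+1})$ is integrable by~\eqref{eq:aux}, because $V_\tau$ and $F$ grow at most quadratically.

We first write one inequality for each part of the scheme. By \textbf{A2}, for every $z$,
\[
\|X_n-\gamma a-z\|^2\le(1-\gamma\lambda)\|X_n-z\|^2-2\gamma(F(X_n)-F(z))+\gamma^2\|a\|^2.
\]
Take $z\sim\mu_\star$ optimally coupled with $X_n$, integrate, and apply~\eqref{eq:heat} to the law of $X_n-\gamma a$. We get
\begin{multline}\label{eq:evi1}
W^2(\nu_{n+1},\mu_\star)\le(1-\gamma\lambda)W^2(\mu_n,\mu_\star)+\gamma^2\E\|a\|^2\\
-2\gamma\left(\cE_F(\mu_n)+\cH(\nu_{n+1})-\cE_F(\mu_\star)-\cH(\mu_\star)\right).
\end{multline}
By the convexity of $R$, for every $z$ in its domain,
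\[
\|X_{n+1}-z\|^2\le\|Y_{n+1}-z\|^2-2\gamma(R(X_{n+1})-R(z))-\gamma^2\|g\|^2.
\]
This time we couple $z\sim\mu_\star$ optimally with $Y_{n+1}$, and obtain
\begin{equation}\label{eq:evi2}
W^2(\mu_{n+1},\mu_\star)\le W^2(\nu_{n+1},\mu_\star)-2\gamma\left(\cE_R(\mu_{n+1})-\cE_R(\mu_\star)\right)-\gamma^2\E\|g\|^2.
\end{equation}

We merge the remainders as in~\cite{skl}. Set $S_1=\gamma\E\|w\|^2$ and $S_2=L\,\E\|X_{n+1}-X_n\|^2$. Since $X_{n+1}-X_n=-\gamma w+\sqrt{2\gamma}\,G_{n+1}$ and $\E\ps{a,G_{n+1}}=0$, Assumption \textbf{A1} gives
\[
\cE_F(\mu_{n+1})\le\cE_F(\mu_n)-\gamma\E\ps{a,w}+\tfrac12S_2.
\]
Moreover, $2\ps{a,w}-\|a\|^2+\|g\|^2=\|w\|^2$, and $\cH(\mu_\star)+\cE_V(\mu_\star)=-\log Z(V)$. Adding~\eqref{eq:evi1} and~\eqref{eq:evi2} therefore gives
\begin{multline}\label{eq:evi3}
W^2(\mu_{n+1},\mu_\star)\le(1-\gamma\lambda)W^2(\mu_n,\mu_\star)\\
-2\gamma\left(\cH(\nu_{n+1})+\cE_V(\mu_{n+1})+\tfrac12(S_1-S_2)+\log Z(V)\right).
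\end{multline}

It remains to recognize the Moreau envelope. The formula for $X_{n+1}-X_n$ shows that $S_2\le2\ell S_1+4\ell d$. Also, $\|v_{n+1}\|\le\|w\|+L\|X_{n+1}-X_n\|$, so $\gamma\E\|v_{n+1}\|^2\le(1+\ell)(S_1+S_2)$ by the Cauchy--Schwarz inequality. Since $(1-5\ell)(1+\ell)\le1-4\ell$,
\[
\tau\E\|v_{n+1}\|^2\le(1-4\ell)S_1+S_2\le S_1-S_2+8\ell d.
\]
By~\eqref{eq:aux}, Lemma~\ref{lem:entropy} and~\eqref{eq:kl}, the expression multiplied by $-2\gamma$ in~\eqref{eq:evi3} is at least
\[
\cH(\tilde\nu_{n+1})+\cE_{V_\tau}(\tilde\nu_{n+1})+\log Z(V)-15\ell d=\KL(\tilde\nu_{n+1}\,|\,\mu[V_\tau])-\Phi_V(\tau)-15\ell d.
\]
We conclude with $\Phi_V(\tau)\le\Phi_V(\gamma)$.

\section{Proof of Theorem~\ref{th:cvx}}

Let $U=V+\frac\alpha2\|\cdot\|^2$. Its smooth part is $\alpha$-strongly convex and $(L+\alpha)$-smooth. We have $\sigma\le1$, so $\alpha\le\sigma^{-2}$. The step size satisfies $\gamma\le\sigma^2/256$ and $(L+\alpha)\gamma\le1/10$. By Lemma~\ref{lem:ridge},
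\[
W^2(\mu_0,\mu[U])\le d\qquad\text{and}\qquad W^2(\mu_\star,\mu[U])\le4\alpha d=\eps^2d/4.
\]
Applying~\eqref{eq:iterated} to $U$ and then Theorem~\ref{th:smoothing}, we get
\[
\frac1dW^2(\mu_n,\mu[U])\le e^{-\alpha\gamma n}+\frac{64\sqrt\gamma}{\alpha\sigma}+\frac{30(L+\alpha)\gamma}\alpha\le\frac{\eps^2}8+\alpha+\alpha=\frac{\eps^2}4.
\]
The triangle inequality completes the proof.

\section{Proof of Corollary~\ref{cor:reduction}}

Let $\alpha=\eps^2/16$, $\sqrt\tau=\alpha^2/32$, $U=V+\frac\alpha2\|\cdot\|^2$ and $\tilde V=U_\tau$. This potential is $1/\tau$-smooth and $\alpha/(1+\alpha\tau)$-strongly convex, so its condition number is at most $1+1/(\alpha\tau)=O(\eps^{-10})$. Its gradient is obtained from $\prox_{\tau U}(y)=\prox_{\beta\tau V}(\beta y)$, where $\beta=1/(1+\alpha\tau)$.

Since $U_\tau\le U$, Theorem~\ref{th:smoothing} gives $\KL(\mu[U]\,|\,\mu[\tilde V])\le\Phi_U(\tau)\le\alpha^2d$. By~\eqref{eq:talagrand},
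\[
W^2(\mu[U],\mu[\tilde V])\le2(1/\alpha+\tau)\alpha^2d\le4\alpha d=\eps^2d/4.
\]
Lemma~\ref{lem:ridge} gives the same bound for $W^2(\mu[V],\mu[U])$, and we conclude by the triangle inequality.

\section{Proof of Theorem~\ref{th:lower}}

\paragraph{One block.}
Let $m\ge1$ be an integer, $r=\lambda^{-1/2}\ge1$ and $Q=[-1,1]^m$. Consider the convex sets
\[
K_m=\left\{(s,x)\in[-r,r]\times\bR^m:\ \dist(x,Q)\le\frac{1+s/r}m\right\},\qquad K_m'=[-r,r]\times Q.
\]
Then $K_m'\subset K_m$, and every point of $K_m$ is within distance $2/m$ of $K_m'$. Let $\rho$ and $\rho'$ be the measure $\mathcal N(0,I/\lambda)$ conditioned on $K_m$ and on $K_m'$, respectively.

For $t\in[0,2]$, let $\omega(t)$ be the mass of $\{\dist(\cdot,Q)\le t/m\}$ divided by the mass of $Q$, both under $\mathcal N(0,I/\lambda)$ on $\bR^m$. The first set lies in $(1+2/m)Q$, so $1\le\omega(t)\le(1+2/m)^m\le e^2$. For $t<t'$, consider the $2m$ disjoint slabs
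\[
\{1+t/m<\pm x_i\le1+t'/m,\ \ |x_j|\le1\text{ for }j\ne i\}.
\]
Each has relative mass at least $e^{-9/2}(t'-t)/(2m)$, so $\omega(t')-\omega(t)\ge e^{-9/2}(t'-t)$. Under $\rho$, the variable $u=s/r$ has density proportional to $e^{-u^2/2}\omega(1+u)$ on $[-1,1]$. Hence
\begin{equation}\label{eq:truemean}
\int\frac sr\,d\rho\ge\frac1{2e^2}\int_0^1ue^{-u^2/2}\left(\omega(1+u)-\omega(1-u)\right)du\ge c_0:=\frac{e^{-7}}3.
\end{equation}
Moreover, $\rho\ge e^{-2}\rho'$, and $\rho'$ has independent coordinates of variance at least $e^{-1/2}/3$. Therefore $\Cov(\rho)\succeq\frac13e^{-5/2}I\succeq I/49$.

\paragraph{The scheme on one block.}
Assume $\gamma\lambda\le1$, and set $a=(1-\gamma\lambda)^2$, so that $1-a\ge\gamma\lambda$. Let $(X_n,Y_n)$ and $(X_n',Y_n')$ be the schemes for $K_m$ and $K_m'$, started at $0$ and driven by the same noise. The vectors $U_n=Y_n-X_n$ and $U_n'=Y_n'-X_n'$ lie in the normal cones of these sets at $X_n$ and $X_n'$. Since $X_n'\in K_m$ and $\dist(X_n,K_m')\le2/m$,
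\[
\ps{U_n,X_n-X_n'}\ge0,\qquad\ps{U_n',X_n-X_n'}\le\frac2m\|U_n'\|.
\]
Expanding the left-hand side of the identity $\|Y_n-Y_n'\|^2=a\|X_{n-1}-X_{n-1}'\|^2$, we deduce
\begin{equation}\label{eq:compare}
\|X_n-X_n'\|^2\le a\|X_{n-1}-X_{n-1}'\|^2+\frac4m\|U_n'\|.
\end{equation}

Let $x_n,y_n,u_n$ denote one fixed coordinate of $X_n',Y_n',U_n'$. Then $x_n$ is the projection of $y_n$ onto a centered interval of half-length at least $1$, so $y_n^2\ge x_n^2+2|u_n|$. Consequently $2\E|u_n|\le a\E x_{n-1}^2+2\gamma-\E x_n^2$, and telescoping gives
\[
\sum_{j=1}^na^{n-j}\E|u_j|\le\frac\gamma{1-a}\le\frac1\lambda.
\]
Given the past, $y_n$ is Gaussian with variance $2\gamma$, and its mean lies in the interval. For a standard Gaussian variable $G$ and $t\ge0$, the ratio $\E(G-t)_+^2/\E(G-t)_+$ is the mean of the density proportional to $ze^{-z^2/2-tz}$ on $(0,\infty)$. This mean decreases with $t$ and equals $\sqrt{\pi/2}$ at $t=0$. Hence $\E u_n^2\le2\sqrt\gamma\,\E|u_n|$. Summing over the $m+1\le2m$ coordinates,
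\[
\sum_{j=1}^na^{n-j}\E\|U_j'\|^2\le\frac{4m\sqrt\gamma}\lambda.
\]
By~\eqref{eq:compare} and the Cauchy--Schwarz inequality,
\[
\E\|X_n-X_n'\|^2\le\frac4m\left(\frac1{\gamma\lambda}\right)^{1/2}\left(\frac{4m\sqrt\gamma}\lambda\right)^{1/2}=\frac{8r^2}{(m\sqrt\gamma)^{1/2}}.
\]
By symmetry, $\E X_n'=0$. Let $M=(32/c_0^2)^2$. If $m\sqrt\gamma\ge M$, then $\|\E X_n\|\le c_0r/2$. In view of~\eqref{eq:truemean}, we have shown that for every $n$,
\begin{equation}\label{eq:gap}
m\sqrt\gamma\ge M\quad\Longrightarrow\quad\Big\|\E X_n-\int z\,d\rho(z)\Big\|^2\ge\frac{c_0^2}{4\lambda}.
\end{equation}

\paragraph{The product.}
Take $m=\lfloor c_0^2/(64\eps^2)\rfloor$. For $\eps_0$ small enough, $m\ge1$, and thus $m\ge c_0^2/(128\eps^2)$. Since $d\ge\eps^{-2}\ge4m$, the integer $J=\lfloor d/(2m+2)\rfloor$ is at least $d/(8m)$. Define
\[
K=(K_m)^J\times\bR^{d'},\qquad d'=d-J(m+1)\ge d/2.
\]
Both the target and the scheme split over the factors, and \textbf{B2} holds with $\sigma=1/7$.

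Now let $\gamma>0$ be arbitrary, and suppose that $W^2(\mu_n,\mu_\star)\le\eps^2d/\lambda$. The last $d'$ coordinates of the $n$-th iterate are independent centered Gaussian variables of variance $v/\lambda$, where $v=2\gamma\lambda\sum_{j<n}a^j$ and $a=(1-\gamma\lambda)^2$. Comparing these marginals with those of $\mu_\star$ gives $|1-\sqrt v|\le\sqrt2\,\eps$. In particular, $n\ge1$ and $2\gamma\lambda\le v\le2$, so $\gamma\lambda\le1$.

If $m\sqrt\gamma\ge M$, then~\eqref{eq:gap} yields
\[
W^2(\mu_n,\mu_\star)\ge\frac{Jc_0^2}{4\lambda}\ge\frac{c_0^2d}{32m\lambda}\ge\frac{2\eps^2d}\lambda,
\]
which is a contradiction. Hence $\gamma\le M^2/m^2\le C\eps^4$ for a universal constant $C$. Decreasing $\eps_0$ if necessary, we have $\gamma\lambda\le\eps\le1/2$. Finally,
\[
1-a^n=(1-\gamma\lambda/2)\,v\ge(1-\eps)(1-3\eps),
\]
so that $e^{-4\gamma\lambda n}\le a^n\le4\eps$. This gives $n\ge\log(1/(4\eps))/(4C\lambda\eps^4)$, and the theorem follows.

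\section{Proof of Proposition~\ref{prop:slow}}

Let $\eta=10^{-4}$, $\mathbf1=(1,\dots,1)$ and $a=e_1+d^{-1/2}\mathbf1$, so that $\|a\|^2\le4$ and $\ps{a,\mathbf1}\ge\sqrt d$. Let $V(x)=\ps{\mathbf1,x}$ on
\[
K=\{x:\ x_i\ge-1\text{ for all }i,\ \ \ps{a,x}\ge-\eta\sqrt d\},
\]
and $V=+\infty$ elsewhere. Then $\mu[V]$ is a product of centered exponential laws, conditioned on the last constraint. The product measure is isotropic, and its unit linear functionals have fourth moments at most $9$. By Chebyshev's inequality, it violates the last constraint with probability at most $4/(\eta^2d)$. By the Cauchy--Schwarz inequality, the mean of $\mu[V]$ therefore has norm $o(1)$, and its covariance is $I+o(1)$ in operator norm, as $d\to\infty$.

The target in the statement is the centered translate of $\mu[V]$. Proximity operators are nonexpansive, so starting at the mean of $\mu[V]$ rather than at $0$ moves every iterate by $o(1)$. It is thus enough to study the scheme for $\mu[V]$ started at $0$. Let $\gamma\le\eta$, and choose $n_0$ such that $t=n_0\gamma\in[4\eta,5\eta]$.

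The point $X_{n+1}$ is the projection of $X_n-\gamma\mathbf1+\sqrt{2\gamma}\,G_{n+1}$ onto $K$. Since $0\in K$, we have $\E\|X_{n+1}\|^2\le(1+\gamma)\E\|X_n\|^2+4\gamma d$. For $n\le n_0$, this gives $\E\|X_n\|^2\le4d(e^{5\eta}-1)\le d/100$, and so $W(\mu_n,\mu[V])\ge\sqrt d/2$ for large $d$.

For later times, let $S_n=\sqrt{2\gamma}\sum_{j\le n}G_j$. The optimality conditions of the projection give
\[
X_n=S_n-n\gamma\mathbf1+\ell_n+A_na.
\]
Here $A_n$ and the coordinates $\ell_{n,i}$ start at $0$ and are nondecreasing, and $\ell_{n,i}$ increases only at times when $X_{n,i}=-1$. Considering the last such time up to $n_0$, we get
\[
\ell_{n_0,i}\le(M_i-1/2)_+\le8M_i^4,\qquad M_i=\max_{j\le n_0}|S_{j,i}|.
\]
Doob's inequality gives $\E M_i^4\le38t^2$, so $\E\ell_{n_0,i}\le304t^2\le t/2$. Since $X_{n_0}\in K$,
\[
-\eta\sqrt d\le\E\ps{a,X_{n_0}}\le-\frac t2\sqrt d+4\,\E A_{n_0}.
\]
Hence $\E A_{n_0}\ge\eta\sqrt d/4$. For $n_0\le n\le\eta\sqrt d/(8\gamma)$, the first coordinate satisfies
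\[
\E X_{n,1}\ge\E A_{n_0}-n\gamma\ge\eta\sqrt d/8.
\]
Comparing the means, we obtain $W(\mu_n,\mu[V])\ge\eta\sqrt d/8-o(1)$. The proposition follows with $c=\eta/10$.

\end{document}
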